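\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\1}{\mathbf 1}
\newcommand{\ol}{\overline}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Integrability of Brownian loop soup clusters via conformal welding}
\author{Claude}
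\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exact formulas for the clusters of the planar Brownian loop soup at every subcritical intensity $\theta\in(0,1/2)$. We determine the probability that the two sides of an annulus are connected when each carries a Poisson cloud of Brownian excursions, and the law of the conformal radius of the hole that a cluster leaves around a point. We deduce a closed formula for the height gap of the loop soup field of Jego, Lupu and Qian. It interpolates between the height gap of the Gaussian free field and that of planar Brownian motion. Such formulas were known at the critical intensity, where the free field is available. Our proof instead reweights a conformal welding identity from Liouville quantum gravity. This computes the mean of a functional of conformal derivatives, which is exactly the unknown term in the infinitesimal form of conformal restriction.
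\end{abstract}

\section{Introduction}

The Brownian loop soup \cite{LW} is a Poisson collection of planar Brownian loops with an intensity parameter $\theta>0$. For $\theta\le 1/2$ its loops form infinitely many clusters, and the outer boundaries of the outermost ones are a conformal loop ensemble $\mathrm{CLE}_\kappa$ \cite{SW}. At the critical intensity $\theta=1/2$ the clusters are the sign clusters of the Gaussian free field (GFF). This makes them exactly solvable: connection probabilities between boundary components, conformal radii of holes, and the height gap across a cluster boundary are all explicit \cite{Lupu,ALS1,ALS2,ALS3,SS}.

For $\theta<1/2$ there is no such coupling, and CLE describes only the outer boundaries of the clusters. Jego, Lupu and Qian \cite{JLQ1} proved that a macroscopic cluster comes within distance $r$ of a given point with probability $|\log r|^{\theta-1+o(1)}$. They also found that on logarithmic scales the clusters behave like the excursions of a squared Bessel process. In \cite{JLQ2} they built from the clusters a conformally invariant field $h_\theta$ that generalizes the GFF, and showed that it has a constant but non-explicit height gap across the CLE loops. In \cite{JLQ3} they computed the analogous constant for a single Brownian loop, which formally corresponds to $\theta\to0$. More recently, Enguehard \cite{Eng} determined the crossing probability up to multiplicative constants. The preprint \cite{MKS} studies it through Malliavin--Kontsevich--Suhov loop measures and expresses the leading constant, assuming that a sharp asymptotic holds. For Brownian motion without a soup, an exact annulus disconnection probability was obtained in \cite{CFSX}.

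In this paper we show that the exact solvability of the critical clusters extends to the whole subcritical phase. The main tool is the method of Ang, Holden and Sun \cite{AHS}. One starts from a conformal welding identity for Liouville quantum gravity (LQG) surfaces and changes an insertion of the Liouville field. This reweights the interface by a conformal derivative, and comparing an observable on the two sides of the identity then gives information on the interface.

\subsection{Integrability results for subcritical clusters}

Throughout the paper we fix $\theta\in(0,1/2)$. We define $\kappa\in(8/3,4)$ and further parameters by
\begin{equation}\label{eq:par}
2\theta=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\qquad g=\frac4\kappa,\qquad \chi=g-1,\qquad s=s(\lambda)=\sqrt{\chi^2-2g\lambda}.
\end{equation}
All our formulas are even in $s$. They involve the following functions of $t>0$, $\lambda>0$ and $u\ge0$:
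\begin{equation}\label{eq:w}
w(t)=t^{-\theta}\prod_{n\ge1}(1-e^{-2nt})^{1-2\theta},\qquad W_u(\lambda)=\int_0^\infty e^{-\lambda t-u/t}\,w(t)\,dt .
\end{equation}

Let $\D$ be the unit disk and $\A_t=\{e^{-t}<|z|<1\}$. We call $t$ the \emph{modulus} of any annulus conformally equivalent to $\A_t$. We normalize the Brownian excursion measure so that the excursions going from a given boundary circle of $\A_t$ to the other one have mass $1/t$. A \emph{cloud of intensity $u$} on a boundary circle is a Poisson point process whose intensity is $u$ times the measure on excursions from this circle to itself. At $\theta=1/2$, clouds encode constant boundary values of the GFF.

Consider a loop soup of intensity $\theta$ in $\A_t$, a cloud of intensity $u$ on the outer circle and a cloud of intensity $v$ on the inner circle, all independent. We say that the two circles are \emph{connected} if an outer excursion and an inner excursion intersect, or meet a common cluster. Let $P_{u,v}(t)$ be the probability that they are not connected.

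\begin{theorem}\label{thm:crossing}
For $u,v>0$, the function $P_{u,v}$ is the unique bounded continuous function on $(0,\infty)$ such that
\[
\int_0^\infty e^{-\lambda t-(u+v)/t}\,w(t)\,P_{u,v}(t)\,dt=\frac{W_u(\lambda)W_v(\lambda)}{W_0(\lambda)}\qquad\text{for all }\lambda>0 .
\]
\end{theorem}

Setting $\theta=1/2$ in \eqref{eq:w} gives $W_u(\lambda)=\sqrt{\pi/\lambda}\,e^{-2\sqrt{u\lambda}}$. The identity then reduces to $P_{u,v}(t)=e^{-2\sqrt{uv}/t}$, the formula known from the GFF \cite{Lupu,ALS2}.

Next, consider a loop soup in $\D$. For a simply connected domain or a Jordan curve around the origin, let $\CR$ denote its conformal radius seen from $0$. Add an independent cloud of intensity $u$ on $\partial\D$, and remove from $\D$ the closure of the union of the cloud and the clusters that meet it. Let $O^u$ be the component of $0$ in what remains. Also let $\cC_1$ be the outermost cluster of the soup that surrounds $0$. Write $\eta_1$ for its outer boundary and $O_1$ for its \emph{hole}, the component of $\D\setminus\ol{\cC_1}$ containing $0$. By \cite{SSW},
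\begin{equation}\label{eq:SSW}
\E[\CR(\eta_1)^\lambda]=\frac{\cos(\pi\chi)}{\cos(\pi s)},
\end{equation}
and by \cite{QW} the ratio $\CR(O_1)/\CR(\eta_1)$ is independent of $\eta_1$. The next theorem therefore gives the joint law of the two conformal radii.

\begin{theorem}\label{thm:holes}
For $u>0$ and $\lambda>0$,
\begin{align}
\E[\CR(O^u)^\lambda]&=\frac{W_u(\lambda)}{W_0(\lambda)},\label{eq:hole-u}\\
\E\left[\left(\frac{\CR(O_1)}{\CR(\eta_1)}\right)^{\lambda}\right]&=\frac1{\cos(\pi\chi)}\left(\cos(\pi s)-\frac{\pi^{1-\theta}\sqrt{2g}\,\sin(\pi s/g)}{s\,W_0(\lambda)}\right).\label{eq:hole}
\end{align}
\end{theorem}

If the infinite product is dropped from $w$, then \eqref{eq:hole-u} becomes the Laplace transform of the hitting time of $0$ by a squared Bessel process of dimension $2\theta$ started from $2u$. The product is thus the exact correction to the one-dimensional picture of \cite{JLQ1}.

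The field $h_\theta$ of \cite{JLQ2} is the sum of the Minkowski contents of the clusters with independent signs. Its \emph{height gap} is the expected density of the content of $\cC_1$ given $\eta_1$. We compute it in the gauge $r^2|\log r|^{1-\theta}$. The normalization in \cite{JLQ2} differs from this one by a constant factor; see Remark~\ref{rmk:norm}.

\begin{theorem}\label{thm:gap}
Given $\eta_1$, for every point $z$ surrounded by $\eta_1$,
\[
\lim_{r\to0}|\log r|^{1-\theta}\,\P[\operatorname{dist}(z,\cC_1)\le r\mid\eta_1]=H(\theta):=\frac{\sqrt{8\kappa}\,\sin(\pi\theta)\,\sin(\pi\kappa/4)}{\pi^{\theta}\,(4-\kappa)\,|\cos(4\pi/\kappa)|}.
\]
\end{theorem}

As $\theta\to1/2$ we have $H(\theta)\to\sqrt{2\pi}$, which is the height gap of the GFF in this gauge \cite{SS,ALS1}. As $\theta\to0$ we have $H(\theta)\to5$. The Minkowski content of Brownian motion in the gauge $r^2|\log r|$ is $\pi$ times its occupation measure, so this limit matches the value $5/\pi$ of \cite{JLQ3}. Neither value is used in our proof. We do not obtain a formula for the covariance of $h_\theta$, another question raised in \cite{JLQ2}.

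\subsection{The counting measure on cluster boundaries}

For a Jordan curve $\eta\subset\D$ around $0$, let $D_\eta$ be the domain inside $\eta$, let $A_\eta$ be the annulus between $\eta$ and $\partial\D$, and let $T=T(\eta)$ be the modulus of $A_\eta$. Let $\mu$ be the expected counting measure of the outer boundaries of \emph{all} clusters that surround $0$. The three theorems above will follow from the next one.

\begin{theorem}\label{thm:mu}
For $\lambda>0$ and measurable $\zeta\ge0$,
\begin{equation}\label{eq:mu}
\int\zeta(T(\eta))\,\CR(\eta)^\lambda\,\mu(d\eta)=\frac{\pi^{\theta-1}\cos(\pi\chi)\,s}{\sqrt{2g}\,\sin(\pi s/g)}\int_0^\infty\zeta(t)e^{-\lambda t}w(t)\,dt .
\end{equation}
Moreover, the probability that no cluster of a loop soup in $\A_t$ surrounds the origin is
\begin{equation}\label{eq:p}
p(t)=\frac{\sum_{j\in\Z}(-1)^jq^{gj^2+\chi j}}{\prod_{n\ge1}(1-q^n)^{1-2\theta}},\qquad q=e^{-2\pi^2/t}.
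\end{equation}
\end{theorem}

The measure $\mu$ has the conformal restriction property of a Malliavin--Kontsevich--Suhov measure. The link between such measures and loop soups was used in \cite{CG,MKS}, and counting measures of nested CLE loops were studied in \cite{KW}. For the $\mathrm{SLE}_{8/3}$ loop measure, the law of the modulus is due to Ang, Remy and Sun \cite{ARS}. The form of $w$ is what the matter--Liouville--ghost principle described there predicts when the matter consists of $2\theta$ free bosons. We do not assume this principle.

\subsection{Conformal welding and conformal restriction}

The proof has four steps.
\begin{enumerate}
\item A hole contains a fresh loop soup. By counting cluster boundaries inside holes, we express the quantities in Theorems~\ref{thm:crossing} and~\ref{thm:holes} through the joint law of $(T,\CR)$ under $\mu$.
\item The CLE loop $\eta_1$ is the interface in the conformal welding of a quantum annulus and a quantum disk \cite{ACSW,ARS}. Following \cite{AHS}, we change the insertion at the origin. At the value $Q$, the field on the annulus is Gaussian on the welded side of the identity. Comparing its boundary covariance on the two sides gives the mean, given $T$, of a functional of the uniformizing map of $A_\eta$.
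\item We differentiate the conformal restriction property of $\mu$. For a suitable test function, the only term that is not a function of $T$ is the functional from Step 2. This gives a first order differential equation for the law of $T$.
\item We fix the remaining constant using the law of $(T(\eta_1),\CR(\eta_1))$ from \cite{ARS}.
\end{enumerate}

The results of \cite{ARS} alone do not determine $\mu$, because the law of $\eta_1$ has the unknown density $p(T)$ with respect to it. Steps 2 and 3 overcome this. The observable compared in \cite{AHS} and \cite{ARS} is a boundary length, whereas ours is the covariance of the field. Infinitesimal conformal restriction was developed in \cite{CP,GQW}. Baverez and Jego \cite{BJ} used it to explain how the ghost system arises in the welding of the SLE loop on the sphere, and the coefficient $26$ in Step 3 has the same origin.

\medskip
\noindent{\bf Organization of the paper.} Section~\ref{sec:soup} contains the loop soup arguments of Step 1, and Section~\ref{sec:weld} the welding argument of Step 2. In Section~\ref{sec:ode} we carry out Steps 3 and 4 and prove all four theorems. Appendix~\ref{app} recalls two standard variation formulas and derives the form in which we use them.

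\section{Loop soup clusters and their counting measure}\label{sec:soup}

In Section~\ref{sec:pre} we recall the facts about loop soups that we need. In Section~\ref{sec:count} we establish the basic properties of $\mu$, and in Section~\ref{sec:renew} we prove the counting identities.

\subsection{Preliminaries on the Brownian loop soup}\label{sec:pre}

The Brownian loop measure in a domain $D$ is $m_D=\int_Dd^2z\int_0^\infty t^{-1}p_D(t,z,z)\,\P_D^{t,z,z}\,dt$, where $p_D$ is the heat kernel and $\P_D^{t,z,z}$ is the law of the Brownian bridge in $D$. The loop soup $\cL_D$ is a Poisson point process of intensity $\theta m_D$. It is conformally invariant, and its restriction to a subdomain is the soup of that subdomain. The excursion measure has the corresponding properties \cite[Chapter 5]{Law}.

Two loops are in the same cluster if they are joined by a finite chain of intersecting loops. A cluster \emph{surrounds} a point if the point lies in a bounded component of the complement of its closure. We use the following known facts.

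\begin{enumerate}
\item[(L1)] In $\D$ and in $\A_t$, almost surely the closure of each cluster is disjoint from the boundary, and only finitely many clusters have diameter above any given positive number \cite{SW,SWW}. In $\D$ the outer boundaries of the outermost clusters are the Jordan curves of a $\mathrm{CLE}_\kappa$ \cite{SW}. Almost surely $0$ is not in the closure of any cluster \cite{JLQ1}.
\item[(L2)] For a deterministic closed set $K$, let $\cL^K$ be the set of loops of $\cL_D$ whose cluster meets $K$. Let $K^*$ be the closure of the union of $K$ and these loops. Given $\cL^K$, the remaining loops form a loop soup in $D\setminus K^*$. This is the usual strong Markov property of the soup; see \cite[Section 9]{SW}.
\item[(L3)] If a Brownian loop or excursion visits, inside the domain, the closure of a fixed connected set with more than one point, then almost surely it visits the set itself. Indeed, it makes arbitrarily small closed circuits around the hitting point.
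\item[(L4)] Given $\eta_1$, the image of $\cC_1$ under a conformal map from $D_{\eta_1}$ onto $\D$ has a law that depends neither on $\eta_1$ nor on the choice of the map \cite[Theorem 1]{QW}.
\end{enumerate}

\subsection{Properties of the counting measure}\label{sec:count}

\begin{lemma}\label{lem:palm}
Let $\cL=\cL_\D$ and let $\cL'$ be an independent copy. For measurable $F\ge0$,
\[
\E\sum_{\cC}F(\cC,\cL\setminus\cC)=\E\sum_{\cC}F\big(\cC,\cL'_{\D\setminus\ol\cC}\big),
\]
where both sums run over the clusters of $\cL$.
\end{lemma}
\begin{proof}
Almost surely each cluster has a unique loop of largest diameter. Summing over this loop and applying the Mecke formula, we see that the left side equals
\[
\theta\int\E\Big[\1\{\operatorname{diam}\ell>\operatorname{diam}\ell'\text{ for all }\ell'\in\cL^\ell\}\,F\big(\{\ell\}\cup\cL^\ell,\cL\setminus\cL^\ell\big)\Big]\,m_\D(d\ell).
\]
By (L2) with $K=\ell$, we may replace $\cL\setminus\cL^\ell$ by $\cL'_{\D\setminus\ell^*}$. The set $\ell^*$ is the closure of the cluster $\{\ell\}\cup\cL^\ell$, so a second use of the Mecke formula gives the right side.
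\end{proof}

The soups in different components of $\D\setminus\ol\cC$ are independent, and the event $\cC=\cC_1$ depends only on $\cC$ and the soup in the outer component. Hence, given $\cC_1$, the loops in $O_1$ form a soup in $O_1$. Let $\cC_2$ be its outermost cluster around $0$, with outer boundary $\eta_2$ and hole $O_2$, and continue in this way. By conformal invariance, $\CR(O_j)$ is a product of $j$ independent copies of $\CR(O_1)$, so it tends to $0$. The sequence $(\cC_j)$ therefore contains every cluster that surrounds $0$, and $\mu=\sum_{j\ge1}\P[\eta_j\in\cdot\,]$.

For $\lambda>0$ and $u\ge0$ we set
\[
U_u(\lambda)=\int\CR(\eta)^\lambda e^{-u/T(\eta)}\,\mu(d\eta).
\]
Summing a geometric series gives
\begin{equation}\label{eq:geom}
U_0(\lambda)=\frac{\E[\CR(\eta_1)^\lambda]}{1-\E[\CR(O_1)^\lambda]}\in(0,\infty).
\end{equation}
For a simply connected domain $D\subset\D$ containing $0$, let $\mu_D$ be defined like $\mu$ but using $\cL_D$. It is the image of $\mu$ under a conformal map from $\D$ to $D$ fixing $0$. We write $m(K,\eta)$ for the $m_\D$-mass of the loops that meet both $K$ and $\eta$.

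\begin{lemma}\label{lem:mu}
Let $p(t)$ be the probability that no cluster of $\cL_{\A_t}$ surrounds $0$.
\begin{enumerate}
\item[(a)] We have $\P[\eta_1\in d\eta]=p(T(\eta))\,\mu(d\eta)$. The function $p$ is positive and non-increasing, and $p(0+)=1$. In particular, $\mu[T\le t]\le1/p(t)<\infty$.
\item[(b)] For $D$ as above, $\mu_D(d\eta)=\1_{\eta\subset D}\,e^{\theta m(\D\setminus D,\eta)}\,\mu(d\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A cluster around $0$ with outer boundary $\eta$ equals $\cC_1$ if and only if no cluster in $A_\eta$ surrounds $0$. Lemma~\ref{lem:palm} and conformal invariance give the density. The function $p$ is non-increasing because $\cL_{\A_t}$ increases with $t$. If a cluster of $\cL_{\A_t}\subset\cL_\D$ surrounds $0$, then $e^{-t}\D\subset D_{\eta_1}$. Hence $p(t)\ge\P[\CR(\eta_1)<e^{-t}]$. This tends to $1$ as $t\to0$, and it is positive since $-\log\CR(\eta_1)$ is unbounded by \eqref{eq:SSW}.

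(b) A cluster of $\cL_D$ with outer boundary $\eta$ is a cluster of $\cL_\D$ if and only if it is met by no loop of the independent process $\cL_\D\setminus\cL_D$. These loops all visit $\D\setminus D$, which lies outside $\eta$. By (L3), such a loop meets the cluster if and only if it meets $\eta$, up to a null set. Hence $\1_{\eta\subset D}\,\mu=e^{-\theta m(\D\setminus D,\eta)}\mu_D$.
\end{proof}

\subsection{Counting cluster boundaries inside a hole}\label{sec:renew}

Let $K\subset\ol\D$ be a closed connected set containing $\partial\D$. Let $O(K)$ be the component of $\D\setminus K^*$ containing $0$. If $0\in K^*$, we set $O(K)=\emptyset$ and $\CR(O(K))=0$.

\begin{lemma}\label{lem:renew}
Almost surely, the clusters around $0$ whose outer boundary is disjoint from $K$ are exactly the clusters around $0$ of the soup in $O(K)$. Consequently
\begin{equation}\label{eq:renewK}
\E[\CR(O(K))^\lambda]\,U_0(\lambda)=\int\1_{\eta\cap K=\emptyset}\,\CR(\eta)^\lambda\,\mu(d\eta),
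\end{equation}
and
\begin{equation}\label{eq:renewu}
\E[\CR(O^u)^\lambda]=U_u(\lambda)/U_0(\lambda).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $\cC$ surrounds $0$ and that its outer boundary $\eta$ is disjoint from $K$. Since $K$ is connected and contains $\partial\D$, it lies outside $\eta$ and does not meet $\cC$. By (L2), $\cC$ is then a cluster of the soup in a component of $\D\setminus K^*$. This component is simply connected because $K^*$ is connected, and it contains $\ol\cC$ by (L1). It therefore contains $0$. Conversely, by (L1), a cluster of the soup in $O(K)$ has its closure in $O(K)$, so its outer boundary avoids $K$.

Summing $\CR(\eta)^\lambda$ over these clusters and using (L2) gives \eqref{eq:renewK}. Now let $K$ be the union of $\partial\D$ and an independent cloud of intensity $u$, so that $O(K)=O^u$. The excursions that reach a given curve $\eta$ have mass $1/T(\eta)$, so $\P[\eta\cap K=\emptyset]=e^{-u/T(\eta)}$. Averaging \eqref{eq:renewK} over $K$ gives \eqref{eq:renewu}.
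\end{proof}

\begin{lemma}\label{lem:annulus}
The function $P_{u,v}$ is continuous, and
\begin{equation}\label{eq:renewA}
\int\CR(\eta)^\lambda e^{-(u+v)/T(\eta)}P_{u,v}(T(\eta))\,\mu(d\eta)=\frac{U_u(\lambda)U_v(\lambda)}{U_0(\lambda)} .
\end{equation}
\end{lemma}
\begin{proof}
We first work in $\A_t$. Let $K$ be the union of the outer circle and its cloud, and form $K^*$ using $\cL_{\A_t}$. By (L1), $K^*$ is at positive distance from the inner circle. Let $T'$ be the modulus of the annulus between $K^*$ and the inner circle. The excursions from the inner circle that reach $K^*$ have mass $1/T'$. They include all those that end on the outer circle, which have mass $1/t$. By (L3), the two circles are connected if and only if the inner cloud meets $K^*$, up to a null event. Therefore
\begin{equation}\label{eq:PT}
e^{-v/t}P_{u,v}(t)=\E[e^{-v/T'}].
\end{equation}

Now let $K$ be the union of $\partial\D$ and a cloud of intensity $u$ in $\D$. For $\eta_j$ disjoint from $K$, let $T_j'$ be the modulus of $O^u\setminus\ol{D_{\eta_j}}$. We evaluate
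\[
I=\E\sum_{j\ge1}\1_{\eta_j\cap K=\emptyset}\,\CR(\eta_j)^\lambda e^{-v/T'_j}
\]
in two ways. By Lemma~\ref{lem:renew}, the sum runs over the clusters around $0$ of a fresh soup in $O^u$. Mapping $O^u$ to $\D$ gives $I=\E[\CR(O^u)^\lambda]\,U_v(\lambda)$, which is the right side of \eqref{eq:renewA}.

On the other hand, we can apply Lemma~\ref{lem:palm}. Given a cluster with outer boundary $\eta$, the loops outside it form a soup in $A_\eta$. The cloud avoids $\eta$ with probability $e^{-u/T(\eta)}$, and conditionally on this it is a cloud of intensity $u$ in $A_\eta$. Mapping $A_\eta$ to $\A_{T(\eta)}$ and using \eqref{eq:PT}, we find that $I$ is the left side of \eqref{eq:renewA}.

For continuity, keep the cloud in $\D$ and couple all the $\cL_{\A_t}$ as subsets of $\cL_\D$. Write $K_t^*$ and $T'_t$ for the objects built from $\cL_{\A_t}$. By \eqref{eq:PT},
\[
e^{-(u+v)/t}P_{u,v}(t)=\E\big[\1_{\operatorname{dist}(0,K)>e^{-t}}\,e^{-v/T_t'}\big].
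\]
Fix $t$. Almost surely neither $K$ nor any loop has distance exactly $e^{-t}$ from $0$. When the indicator is $1$, the set $K_t^*$ is at positive distance from the inner circle, and only finitely many loops have diameter at least half of this distance. Hence $K_{t'}^*=K_t^*$ for $t'$ close to $t$. The integrand is thus almost surely continuous at $t$, and dominated convergence applies.
\end{proof}

\section{Conformal derivatives via conformal welding}\label{sec:weld}

In this section we prove Proposition~\ref{prop:JM}, which is our input from LQG. We set
\begin{equation}\label{eq:star}
\gamma=\sqrt\kappa,\qquad Q=\frac\gamma2+\frac2\gamma,\qquad\lambda_*=\frac{(Q-\gamma)^2}2=\frac{\chi^2}{2g}=\frac{1-2\theta}{12},
\end{equation}
and note that $1+6Q^2=26-2\theta$. We also set
\[
L(t)=\sum_{n\ge1}\frac n{e^{2nt}-1}=\frac12\sum_{n\ge1}n(\coth(nt)-1).
\]

Let $\cS_t=\{0<\operatorname{Im}y<t\}/2\pi\Z$ be the cylinder of modulus $t$. For a Jordan curve $\eta$ around $0$, let $F:\cS_{T(\eta)}\to A_\eta$ be a conformal map that sends the real circle to $\partial\D$. It is unique up to a rotation of the cylinder. For real $y$ write $F(y)=e^{ik(y)}$, and let $f=k^{-1}$. Both $k$ and $f$ are increasing analytic diffeomorphisms of the circle. With $\av{\cdot}$ denoting the average over one period, define
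\begin{equation}\label{eq:JM}
J(\eta)=\av{(k''/k')^2}=\av{(f'')^2/(f')^3},\qquad M(\eta)=\av{(k')^2}=\av{1/f'}.
\end{equation}
The two forms agree by the substitution $y=f(x)$, and they do not depend on the rotation.

\begin{proposition}\label{prop:JM}
Let $\nu(d\eta)=\CR(\eta)^{\lambda_*}\mu(d\eta)$, which is a finite measure by \eqref{eq:geom}. Under $\nu$, the conditional expectation of $(26-2\theta)J-M$ given $T$ is $24L(T)-1$.
\end{proposition}

The following bound ensures that this expectation is defined. It will also justify differentiating under integrals.

\begin{lemma}\label{lem:bound}
Fix $t_0>0$. All curves with $T(\eta)\ge t_0$ lie in one compact subset of $\D$. For these curves $k'$, $f'$ and their derivatives of any given order are uniformly bounded.
\end{lemma}
\begin{proof}
By Schwarz reflection, $e^{iy}\mapsto F(y)$ extends to a univalent map from $\{e^{-t_0}<|z|<e^{t_0}\}$ to $\C\setminus\{0\}$ that preserves the unit circle. Such maps form a normal family. Their limits wind around $0$, so they are non-constant and hence univalent. This bounds $k'$ from above and below and bounds its derivatives. By Koebe's theorem, the images also contain a fixed neighborhood of $\partial\D$.
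\end{proof}

\subsection{Preliminaries on Liouville fields and the welding identity}

Let $h$ be the free boundary GFF on $\D$ with covariance $G(z,z')=-\log|z-z'|-\log|1-z\ol{z'}|$.

\begin{definition}
Let $\LF_\D$ be the law of $\phi=h-\gamma\log|\cdot|+\mathbf c$, where $\mathbf c$ is sampled from the infinite measure $e^{(\gamma-Q)c}\,dc$ independently of $h$. This is the Liouville field with a $\gamma$-insertion at $0$. We write $\LF_\D=\int_0^\infty\LF_{\D,b}\,db$ for its disintegration over the quantum boundary length $b=\int_{\partial\D}e^{\gamma\phi/2}$, defined as Gaussian multiplicative chaos.

Let $\LF_t$ be the law of the sum of a free boundary GFF on $\cS_t$ and an independent constant sampled from Lebesgue measure.
\end{definition}

Modulo additive constants, the trace of the free boundary GFF of $\cS_t$ on the real circle is a centered Gaussian field with covariance
\begin{equation}\label{eq:Gamma}
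\Gamma_t(y,y')=2\sum_{n\ge1}\frac{\coth(nt)}n\cos(n(y-y')).
\end{equation}
Indeed, the least Dirichlet energy of a function on $\cS_t$ with boundary values $\cos(ny)$ on the real circle is $\pi n\tanh(nt)$. The trace of $h$ on $\partial\D$, as a function of the angle, has covariance $\Gamma_\infty(y,y')=-2\log|2\sin\frac{y-y'}2|$.

Sample $(\phi,\eta)$ from $\LF_\D\times\P[\eta_1\in\cdot\,]$. Let $\psi:\D\to D_\eta$ be a conformal map fixing $0$. Choose the rotations in $\psi$ and in $F$ independently and uniformly, and set
\[
X=\phi\circ\psi+Q\log|\psi'|,\qquad Y=\phi\circ F+Q\log|F'| .
\]
These fields describe the two quantum surfaces cut out by $\eta$.

\begin{proposition}[\cite{FZZ,ACSW,ARS}]\label{prop:weld}
There is a $\sigma$-finite measure $\mathfrak m$ on $(0,\infty)$ such that the law of $(T,Y,X)$ is
\begin{equation}\label{eq:weld}
\mathfrak m(dt)\,\LF_t(dY)\;b(Y)\,\LF_{\D,b(Y)}(dX),
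\end{equation}
where $b(Y)$ is the quantum length of the boundary circle $\{\operatorname{Im}y=t\}$.
\end{proposition}

This statement combines three results. First, $\LF_\D$ is a constant multiple of the quantum disk $\mathrm{QD}_{1,0}$ with one interior marked point, embedded with a uniform rotation \cite[Section 3]{FZZ}. This is an instance of the uniform embedding of \cite{AHS}. Second, cutting $\mathrm{QD}_{1,0}$ along the outermost $\mathrm{CLE}_\kappa$ loop around the marked point gives a pair of surfaces with law $\iint b\,\mathrm{QA}(a,b)\times\mathrm{QD}_{1,0}(b)\,da\,db$, where $\mathrm{QA}(a,b)$ is the quantum annulus with boundary lengths $a$ and $b$ \cite[Section 5]{ACSW}. Third, $\mathrm{QA}=\iint\mathrm{QA}(a,b)\,da\,db$ is a mixture of the measures $\LF_t$ \cite[Theorem 1.4]{ARS}. We will not use the explicit form of $\mathfrak m$.

\subsection{Changing the insertion from $\gamma$ to $Q$}

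\begin{lemma}\label{lem:gauss}
Sample $\eta$ from the probability measure proportional to $\nu$, independently of $h$, and choose the rotation in $k$ uniformly. Given $T=t$, the field
\begin{equation}\label{eq:pull}
y\mapsto h(e^{ik(y)})+Q\log k'(y),
\end{equation}
viewed modulo additive constants, is centered Gaussian with covariance $\Gamma_t$.
\end{lemma}
\begin{proof}
Let $\delta=Q-\gamma$, and let $X_{1/2}$ be the average of $X$ over the circle $|z|=1/2$. We weight both descriptions in Proposition~\ref{prop:weld} by $e^{\delta X_{1/2}}$. We then compare the two resulting joint laws of $T$ and the trace of $Y$ on the real circle.

We start with \eqref{eq:weld}. If $X$ is sampled from $\LF_\D$, the weight contains the factor $e^{\delta\mathbf c}$, which cancels $e^{(\gamma-Q)c}$. Under the weighted measure, $\mathbf c$ is thus Lebesgue distributed and independent of $h$, and the weighted law of $h$ is finite. The boundary length is proportional to $e^{\gamma\mathbf c/2}$, so its weighted law is a constant times $db/b$. In other words, $b\int e^{\delta X_{1/2}}\,\LF_{\D,b}(dX)$ is the same finite constant for almost every $b$. The weighted law of $(T,Y)$ is therefore
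\begin{equation}\label{eq:side1}
\text{const}\cdot\mathfrak m(dt)\,\LF_t(dY).
\end{equation}

We now compute the same law from $(\phi,\eta)$. Fix $\eta$, and let $\vartheta$ be the image under $\psi$ of the uniform probability measure on $|z|=1/2$. Put $\Lambda=\log(2/\CR(\eta))$. The functions $\log|\psi'(z)|$, $\log|\psi(z)/z|$, $\log\big|\frac{\psi(z)-\psi(z')}{z-z'}\big|$ and $\log|1-\psi(z)\ol{\psi(z')}|$ are harmonic in each variable. The mean value property gives
\[
X_{1/2}=(h,\vartheta)+\gamma\Lambda+\mathbf c+Q\log\CR(\eta),\qquad\operatorname{Var}(h,\vartheta)=\Lambda .
\]
It also gives $\int G(z,z')\,\vartheta(dz')=G(z,0)=0$ for $z\in\partial\D$, so $(h,\vartheta)$ is independent of the trace of $h$ on $\partial\D$. Integrating out $(h,\vartheta)$ replaces the weight by
\[
e^{(\delta^2/2+\delta\gamma)\Lambda}\,\CR(\eta)^{\delta Q}e^{\delta\mathbf c}=\text{const}\cdot\CR(\eta)^{\delta^2/2}e^{\delta\mathbf c}=\text{const}\cdot\CR(\eta)^{\lambda_*}e^{\delta\mathbf c}.
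\]
Hence, under the weighted measure, $\eta$, $\mathbf c$ and the trace of $h$ are independent. The law of $\mathbf c$ is Lebesgue measure, the trace of $h$ has its original law, and by Lemma~\ref{lem:mu}(a) the law of $\eta$ is proportional to $p(T)\,\nu$. The trace of $Y$ is \eqref{eq:pull} plus $\mathbf c$.

In both descriptions the average of the trace of $Y$ is Lebesgue distributed, and it is independent of $T$ and of the trace modulo constants. We restrict to the event that this average lies in $[0,1]$ and condition on $T$. Comparing with \eqref{eq:side1} proves the lemma with $p(T)\,\nu$ in place of $\nu$. These two measures have the same conditional laws given $T$, because $p>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:JM}]
Let $\E_t$ denote the conditional expectation given $T=t$ in Lemma~\ref{lem:gauss}. The function
\[
R(y,y')=\Gamma_\infty(k(y),k(y'))-\Gamma_\infty(y,y')=-2\log\left|\frac{\sin\frac{k(y)-k(y')}2}{\sin\frac{y-y'}2}\right|
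\]
is smooth, including on the diagonal. Since $h$ is centered and independent of $k$, taking second moments in Lemma~\ref{lem:gauss} gives
\[
\E_t\big[R(y,y')+Q^2\log k'(y)\log k'(y')\big]=\Gamma_t(y,y')-\Gamma_\infty(y,y'),
\]
when both sides are tested against functions of mean zero in each variable. Both sides are smooth by Lemma~\ref{lem:bound}, so their mixed derivatives $\partial_y\partial_{y'}$ agree pointwise.

Let $Sk=(k''/k')'-\frac12(k''/k')^2$ be the Schwarzian derivative. Taylor expansion gives, as $y'\to y$,
\begin{equation}\label{eq:schw}
\frac{k'(y)k'(y')}{(k(y)-k(y'))^2}=\frac1{(y-y')^2}+\frac{Sk(y)}6+o(1).
\end{equation}
We have
\[
\partial_y\partial_{y'}R=-2\left(\frac{k'(y)k'(y')}{4\sin^2\frac{k(y)-k(y')}2}-\frac1{4\sin^2\frac{y-y'}2}\right),
\]
and $1/(4\sin^2\frac a2)=a^{-2}+\frac1{12}+o(1)$ as $a\to0$. So on the diagonal $\partial_y\partial_{y'}R=-\frac13Sk-\frac16((k')^2-1)$. By \eqref{eq:Gamma}, the mixed derivative of $\Gamma_t-\Gamma_\infty$ on the diagonal is $4L(t)$. Averaging over $y$ and using $\av{Sk}=-J/2$, we obtain
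\[
\E_t\Big[\frac J6-\frac{M-1}6+Q^2J\Big]=4L(t).
\]
Since $1+6Q^2=26-2\theta$, this is the claim.
\end{proof}

\section{The equation for the modulus and proofs of the main theorems}\label{sec:ode}

In Section~\ref{sec:mod} we combine Proposition~\ref{prop:JM} with conformal restriction to find the law of $T$ under $\mu$ up to a constant. In Section~\ref{sec:const} we compute this constant and prove Theorem~\ref{thm:mu}. The remaining theorems follow in Section~\ref{sec:final}.

\subsection{The law of the modulus}\label{sec:mod}

Fix $x\in\R$. For $\tau\ge0$, let $K_\tau$ be the radial slit from $e^{ix}$ such that $\CR(\D\setminus K_\tau)=e^{-\tau}$. Let $\Phi_\tau:\D\setminus K_\tau\to\D$ be the conformal map with $\Phi_\tau(0)=0$ and $\Phi_\tau'(0)=e^\tau$. For $\eta$ disjoint from $K_\tau$ write $\eta^\tau=\Phi_\tau(\eta)$, so that $\CR(\eta^\tau)=e^\tau\CR(\eta)$. The next lemma is proved in Appendix~\ref{app}.

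\begin{lemma}\label{lem:var}
Let $T$ and $f$ be associated with $\eta^\tau$, and evaluate $f',f'',f'''$ and $Sf$ at $x$. Then
\begin{align}
\partial_\tau T&=-(f')^2,\label{eq:dT}\\
\partial_\tau f'&=\frac{(f'')^2}{2f'}-\frac43f'''+\frac{f'}6+\Big(4L(T)-\frac16\Big)(f')^3,\label{eq:df}\\
\partial_\tau m(K_\tau,\eta)&=\frac{1-(f')^2}6-\frac{Sf}3+\Big(\frac1T+4L(T)\Big)(f')^2.\label{eq:dm}
\end{align}
\end{lemma}

\begin{proposition}\label{prop:mod}
There is a constant $N\in(0,\infty)$ such that the law of $T$ under $\mu$ is $Nw(t)\,dt$.
\end{proposition}
\begin{proof}
Let $\zeta$ be smooth with support in $[t_0,t_1]\subset(0,\infty)$. We use the test function
\[
\Psi(\eta)=\CR(\eta)^{\lambda_*}\,\frac{\zeta(T(\eta))}{f'(x)} .
\]
By conformal invariance and Lemma~\ref{lem:mu}(b),
\begin{equation}\label{eq:restr}
\int\Psi\,d\mu=\int\1_{\eta\cap K_\tau=\emptyset}\,\Psi(\eta^\tau)\,e^{\theta m(K_\tau,\eta)}\,\mu(d\eta).
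\end{equation}
We first check that we can differentiate under the integral. Since $T(\eta^\tau)\le T(\eta)$, only curves with $T(\eta)\ge t_0$ contribute. By Lemma~\ref{lem:bound}, for $\tau$ below a deterministic threshold all these curves avoid $K_\tau$, and their images $\eta^\tau$ stay in a compact subset of $\D$. Thus $T(\eta^\tau)$ is bounded below, and the right sides of \eqref{eq:dT}--\eqref{eq:dm} are uniformly bounded. In particular, for small $\tau$ only curves with $T(\eta)\le t_1+1$ contribute. These have finite mass by Lemma~\ref{lem:mu}(a), so dominated convergence applies.

Differentiating \eqref{eq:restr} at $\tau=0$ gives
\begin{equation}\label{eq:ward}
0=\int\left(-\zeta'(T)f'+\zeta(T)\Big[\frac{\lambda_*}{f'}-\frac{\partial_\tau f'}{(f')^2}+\theta\,\frac{\partial_\tau m}{f'}\Big]\right)d\nu .
\end{equation}
We now average over $x$. We have $\av{f'}=1$. Integration by parts gives $\av{f'''/(f')^2}=2J$, and hence $\av{Sf/f'}=2J-\frac32J=J/2$. Therefore
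\[
\av{-\frac{\partial_\tau f'}{(f')^2}}=\frac{13}6J-\frac M6+\frac16-4L(T),\qquad
\av{\frac{\partial_\tau m}{f'}}=\frac{M-1-J}6+\frac1T+4L(T).
\]
Since $\lambda_*=(1-2\theta)/12$, the average of the square bracket in \eqref{eq:ward} is
\[
\frac{(26-2\theta)J-M}{12}+\frac{1-\theta}6-4(1-\theta)L(T)+\frac\theta T .
\]
By Proposition~\ref{prop:JM}, its conditional expectation given $T=t$ is
\[
\lambda_*+\frac\theta t-2(1-2\theta)L(t)=-\frac{\omega'(t)}{\omega(t)},\qquad\text{where }\omega(t)=e^{-\lambda_*t}w(t).
\]
Thus \eqref{eq:ward} says that $\int(\zeta\omega)'(T)\,\omega(T)^{-1}\,d\nu=0$ for every $\zeta$. The law of $T$ under $\omega(T)^{-1}\nu$ has zero distributional derivative, so the law of $T$ under $\nu$ is a constant multiple of $\omega(t)\,dt$.

To pass from $\nu$ to $\mu$, we use that $T(\eta_1)$ and $e^{T(\eta_1)}\CR(\eta_1)$ are independent \cite[Theorem 1.8]{ARS}. Let $\rho(\lambda)=\E[(e^{T(\eta_1)}\CR(\eta_1))^\lambda]$. Since $\mu=p(T)^{-1}\P[\eta_1\in\cdot\,]$, for measurable $\zeta\ge0$ and $\lambda>0$ we have
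\begin{equation}\label{eq:indep}
\int\zeta(T)\,\CR^\lambda\,d\mu=\rho(\lambda)\int\zeta(T)e^{-\lambda T}\,d\mu .
\end{equation}
Taking $\lambda=\lambda_*$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mu}}\label{sec:const}

In our notation, \cite[Theorem 1.7]{ARS} states that
\begin{equation}\label{eq:ARS}
\E[e^{-\lambda T(\eta_1)}]=C_\kappa\,\frac{\sin(\pi s/g)}{s\cos(\pi s)},\qquad C_\kappa=\frac{\chi\cos(\pi\chi)}{\sin(\pi\chi/g)} .
\end{equation}
(The modulus used there is $T/2\pi$.) For $\lambda>\lambda_*$ we have $s=i\sigma$ with $\sigma=\sqrt{2g(\lambda-\lambda_*)}$. We invert the Laplace transform using
\[
\frac{\sinh(\pi\sigma/g)}{\cosh(\pi\sigma)}=\sum_{j\in\Z}(-1)^je^{-\pi\sigma|2j+\chi/g|},\qquad
\frac{e^{-\pi\sigma|a|}}\sigma=\int_0^\infty e^{-(\lambda-\lambda_*)t}\,\frac{e^{-\pi^2ga^2/(2t)}}{\sqrt{2\pi gt}}\,dt .
\]
With $q=e^{-2\pi^2/t}$, the density of $T(\eta_1)$ is therefore
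\begin{equation}\label{eq:dens}
\frac{C_\kappa}{\sqrt{2\pi gt}}\,e^{\lambda_*t-\pi^2\lambda_*/t}\sum_{j\in\Z}(-1)^jq^{gj^2+\chi j}.
\end{equation}
By Lemma~\ref{lem:mu}(a) and Proposition~\ref{prop:mod}, this density also equals $Np(t)w(t)$. The modular transformation of the Dedekind eta function gives
\[
w(t)=\pi^{1/2-\theta}\,t^{-1/2}\,e^{\lambda_*t-\pi^2\lambda_*/t}\prod_{n\ge1}(1-q^n)^{1-2\theta}.
\]
Dividing \eqref{eq:dens} by $w(t)$, we see that for almost every $t$, the quantity $Np(t)$ is $\pi^{\theta-1}C_\kappa/\sqrt{2g}$ times the right side of \eqref{eq:p}. This holds for every $t$, since $p$ is monotone and the right side of \eqref{eq:p} is continuous. Letting $t\to0$ and using $p(0+)=1$, we obtain \eqref{eq:p} and
\begin{equation}\label{eq:N}
N=\frac{\pi^{\theta-1}C_\kappa}{\sqrt{2g}} .
\end{equation}
Finally, by independence $\rho(\lambda)$ is the ratio of \eqref{eq:SSW} and \eqref{eq:ARS}, that is, $\rho(\lambda)=s\cos(\pi\chi)/(C_\kappa\sin(\pi s/g))$. Substituting this and \eqref{eq:N} into \eqref{eq:indep} proves \eqref{eq:mu}.\qed

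\begin{remark}
Formula \eqref{eq:p} can be checked in three limits. As $\theta\to0$ it gives $p\equiv1$, by Euler's pentagonal number theorem. As $\theta\to1/2$ it gives the probability that a Brownian bridge of duration $t$ stays in $(-\pi,\pi)$, in agreement with the GFF description in \cite{ALS3}. For small $t$ it gives $1-p(t)\sim2\theta q$, which to leading order is the expected number of loops that wind around $\A_t$.
\end{remark}

\subsection{Proofs of Theorems~\ref{thm:crossing}, \ref{thm:holes} and~\ref{thm:gap}}\label{sec:final}

By Theorem~\ref{thm:mu},
\begin{equation}\label{eq:U}
U_u(\lambda)=N\rho(\lambda)W_u(\lambda)=\frac{\pi^{\theta-1}\cos(\pi\chi)\,s}{\sqrt{2g}\,\sin(\pi s/g)}\,W_u(\lambda).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
Apply \eqref{eq:mu} to the left side of \eqref{eq:renewA} and \eqref{eq:U} to its right side, and cancel the factor $N\rho(\lambda)$. This gives the stated identity. Continuity was proved in Lemma~\ref{lem:annulus}, and uniqueness follows from the injectivity of the Laplace transform.
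\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holes}]
Equation \eqref{eq:hole-u} follows from \eqref{eq:renewu} and \eqref{eq:U}. Let $Z=\log(\CR(\eta_1)/\CR(O_1))$, which is independent of $\eta_1$ by (L4). Then \eqref{eq:geom} can be rewritten as
\begin{equation}\label{eq:Z}
\E[e^{-\lambda Z}]=\frac1{\E[\CR(\eta_1)^\lambda]}-\frac1{U_0(\lambda)} .
\end{equation}
By \eqref{eq:SSW} and \eqref{eq:U}, this is \eqref{eq:hole}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
As $\lambda\to0$ we have $\E[\CR(\eta_1)^\lambda]=1+O(\lambda)$ and $\rho(\lambda)\to1$. Also $W_0(\lambda)\sim\Gamma(1-\theta)\lambda^{\theta-1}$, because $w(t)\sim t^{-\theta}$ as $t\to\infty$. Hence \eqref{eq:Z} gives
\[
1-\E[e^{-\lambda Z}]\sim\frac{\lambda^{1-\theta}}{N\,\Gamma(1-\theta)} .
\]
The left side equals $\lambda\int_0^\infty e^{-\lambda a}\P[Z>a]\,da$. By the Tauberian theorem for monotone densities \cite[Section XIII.5]{Fel}, as $a\to\infty$,
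\[
\P[Z>a]\sim\frac{a^{\theta-1}}{N\,\Gamma(1-\theta)\Gamma(\theta)}=\frac{\sin(\pi\theta)}{\pi N}\,a^{\theta-1}=H(\theta)\,a^{\theta-1}.
\]
The last equality uses \eqref{eq:N}, together with $\sin(\pi\chi/g)=\sin(\pi\kappa/4)$ and $\cos(\pi\chi)=|\cos(4\pi/\kappa)|$.

Now condition on $\eta_1$ and fix $z\in D_{\eta_1}$. By (L4), the conformal radius at $z$ of the hole of $\cC_1$ containing $z$ has the law of $e^{-Z}$ times the conformal radius of $D_{\eta_1}$ at $z$. By Koebe's theorem, it lies between $\operatorname{dist}(z,\cC_1)$ and $4\operatorname{dist}(z,\cC_1)$. So the probability in the theorem lies between two quantities of the form $\P[Z>|\log r|+O(1)]$, and the claim follows.
\end{proof}

\begin{remark}\label{rmk:norm}
In \cite{JLQ2} the Minkowski contents are normalized by the probability $Z_r$ that a cluster of $\cL_\D$ meets both $e^{-1}\partial\D$ and $r\D$. Let $K=\{e^{-1}\le|z|\le1\}$ and $n_\theta=\mu[\eta\cap K\ne\emptyset]$. This is positive, and it is finite by Lemma~\ref{lem:mu}(a), since curves around $0$ that meet $K$ have bounded modulus $T$. By \eqref{eq:renewK} we have $1-\E[\CR(O(K))^\lambda]\sim n_\theta/U_0(\lambda)$ as $\lambda\to0$. The argument above then gives $Z_r\sim n_\theta H(\theta)|\log r|^{\theta-1}$. So the normalization of \cite{JLQ2} and that of Theorem~\ref{thm:gap} differ by a constant factor, which depends on the reference radius $e^{-1}$.
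\end{remark}

\appendix
\section{Background on Loewner variations}\label{app}

In this appendix we prove Lemma~\ref{lem:var}. We write $f$ and $T$ for the objects associated with $\eta^\tau$.

\subsection{Variation of the uniformizing map}

The maps $\Phi_\tau$ solve the radial Loewner equation with constant driving function $x$. A boundary point $e^{iy}$ therefore moves with angular velocity $\cot\frac{y-x}2$. The Loewner vector field of the cylinder $\cS_t$ is
\[
V_t(a)=\cot\frac a2+4\sum_{n\ge1}\frac{\sin(na)}{e^{2nt}-1}=\frac2a+\Big(4L(t)-\frac16\Big)a+O(a^3).
\]
It is real on $\R$ and has imaginary part $-1$ on $\R+it$, so it decreases the modulus at unit speed. Seen in the cylinder that uniformizes $A_\eta$, the slits $K_\tau$ form an annulus Loewner chain run at speed $f'(x)^2$; see \cite{Zhan1}. This gives \eqref{eq:dT} and
\[
\partial_\tau f(y)+f'(y)\cot\frac{y-x}2=f'(x)^2\,V_T(f(y)-f(x))+\text{const},
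\]
where the constant accounts for the choice of rotation. Hence $\partial_\tau f'(x)$ is the coefficient of $y-x$ in the expansion of
\[
f'(x)^2\,V_T(f(y)-f(x))-f'(y)\cot\frac{y-x}2
\]
around $y=x$. The first term contributes $\frac{(f'')^2}{2f'}-\frac13f'''+(4L(T)-\frac16)(f')^3$, and the second contributes $-f'''+\frac16f'$. Their sum is \eqref{eq:df}.

\subsection{Variation of the loop measure}

For a domain $D\subset\D$ that contains a one-sided neighborhood of $\partial\D$, let $\mathcal P_D(x,y)$ be its boundary Poisson kernel between $e^{ix}$ and $e^{iy}$. We normalize it so that $\mathcal P_D(x,y)\sim(y-x)^{-2}$ as $y\to x$. The decomposition of the Brownian loop measure into bubbles attached to a growing slit \cite{LW} (see also \cite{Law2} and \cite[Section 7.1]{Zhan2}) gives
\begin{equation}\label{eq:bubble}
\partial_\tau m(K_\tau,\eta)=2\lim_{y\to x}\big(\mathcal P_\D(x,y)-\mathcal P_{A_{\eta^\tau}}(x,y)\big).
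\end{equation}
The limit is the mass of the Brownian bubbles at $e^{ix}$ that reach $\eta^\tau$. The factor $2$ is the growth rate of the half-plane capacity of the slit.

Off the diagonal, $-\mathcal P_D/\pi$ is the kernel of the Dirichlet-to-Neumann operator of $D$ on $\partial\D$. Its Fourier multiplier is $|n|$ for $\D$. For $\A_t$ with zero data on the inner circle it is $n\coth(nt)$, read as $1/t$ when $n=0$. Therefore
\[
\mathcal P_\D(0,a)=\frac1{4\sin^2\frac a2},\qquad
\mathcal P_{\A_t}(0,a)=\frac1{4\sin^2\frac a2}-\frac1{2t}-\sum_{n\ge1}n(\coth(nt)-1)\cos(na).
\]
By conformal covariance, $\mathcal P_{A_{\eta^\tau}}(x,y)=f'(x)f'(y)\,\mathcal P_{\A_T}(f(x),f(y))$. Using \eqref{eq:schw} for $f$, we obtain
\[
\mathcal P_{A_{\eta^\tau}}(x,y)=\frac1{(y-x)^2}+\frac{Sf(x)}6+\Big(\frac1{12}-\frac1{2T}-2L(T)\Big)f'(x)^2+o(1).
\]
Since $\mathcal P_\D(x,y)=(y-x)^{-2}+\frac1{12}+o(1)$, equation \eqref{eq:bubble} becomes \eqref{eq:dm}.\qed

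\begin{remark}
Conventions for the loop measure differ by a factor of $2$ in the literature, so we verify the constant in \eqref{eq:bubble} for our measure $m_\D$. For the circle of radius $e^{-t}$, formula \eqref{eq:dm} at $\tau=0$ gives $1/t+4L(t)$. By symmetry, this must also be the rate obtained when the whole boundary moves inward at unit speed. Separation of variables on the half-cylinder shows that the loops in $\D$ meeting both $|z|=e^{-\tau}$ and $|z|=e^{-t}$ have mass
\[
\log\frac t{t-\tau}+2\sum_{n\ge1}\log\frac{1-e^{-2nt}}{1-e^{-2n(t-\tau)}},
\]
whose derivative at $\tau=0$ is indeed $1/t+4L(t)$.
\end{remark}

\end{document}
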